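# Bach-flat metrics at critical regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avalos, Cogo and Royo Abrego proved that on a closed four-manifold, critical points of the Weyl energy of class $W^{2,q}$, $q>2$, are smooth up to a conformal factor and a diffeomorphism. We prove regularity at the scale-invariant endpoint $q=2$ for uniformly elliptic metrics. We also prove it for uniformly elliptic critical points of finite energy that have only one derivative, in $L^4$. Neither continuity nor smallness is assumed. The change of coordinates is quasiconformal and in general cannot be Lipschitz, but the resulting smooth manifold is diffeomorphic to the original one. The method also gives the Weyl–Schouten theorem for uniformly elliptic $W^{1,n}$ metrics in every dimension $n\ge4$.

## 1. Introduction

Manifolds are smooth, without boundary, and of dimension $n\ge4$. For $n=4$, the critical points of the Weyl energy
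$$\mathbf W(g)=\int|W_g|_g^2\,d\mu_g$$
are the Bach-flat metrics.

### Known results

Tian–Viaclovsky [TV] proved $\varepsilon$-regularity estimates for smooth Bach-flat metrics. Isolated singularities were studied by Streets [St] and Laurain–Martino [LM]. Liimatainen–Salo [LS] proved that Bach-flat metrics of class $C^r$, $r>3$, are locally conformal to smooth metrics in suitable coordinates.

The best result for general rough metrics is that of Avalos, Cogo and Royo Abrego [ACR, Theorem 1.1]. If $g\in W^{2,q}$, $q>2$, is critical on a closed four-manifold, then $\Phi^*(u^2g)$ is smooth for some positive $u\in W^{2,q}$ and some $W^{3,q}$ diffeomorphism $\Phi$.

For the equation $W_g=0$, Julin–Liimatainen–Salo [JLS] proved local conformal flatness when $g\in W^{1,n}\cap C^\alpha$, $\alpha>0$. This addresses a question in [IM, §2.7]. A global statement for $W^{2,q}$, $q>n/2$, is [ACR, Theorem 1.4].

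The hypotheses in [LS, ACR, JLS] are subcritical, and they force $g$ to be Hölder continuous. At critical regularity there are results for *immersions* [Be, La]. In particular, [Be] gives $L^p$ estimates for the Weyl tensor of Bach-flat hypersurfaces. Martino–Rivière [MR] construct harmonic coordinates under critical Lorentz-space hypotheses.

### New results

Let $\mathcal A=L^\infty_{loc}\cap W^{1,n}_{loc}$. A **weak metric** is a measurable Riemannian metric with $g,g^{-1}\in\mathcal A$ in smooth charts. It need not be continuous. Its curvature is a distribution in $W^{-1,n}_{loc}$ (see §4).

Let $n=4$ and $W_g\in L^2_{loc}$. Call a compactly supported symmetric tensor $\kappa\in\mathcal A$ *admissible* if $t\mapsto W_{g+t\kappa}$ is a $C^1$ curve in $L^2_{loc}$ near $t=0$. Call $g$ a **finite-energy critical point** if
$$\frac d{dt}\Big|_{t=0}\mathbf W(g+t\kappa)=0\tag{1}$$
for all admissible $\kappa$. Here the energy is computed on a relatively compact neighbourhood of $\operatorname{supp}\kappa$. Every finite-energy local minimizer among weak metrics is such a point.

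A homeomorphism $f\in W^{1,1}_{loc}$ is **of class $\mathcal G$** if, in local charts,
$$Df=e^\psi H,\qquad \psi\in W^{1,n}_{loc},\qquad H,H^{-1}\in\mathcal A .$$
Such a map is locally quasiconformal. Both it and its inverse lie in $W^{2,s}_{loc}$ for all $s<n$.

**Theorem A.** *Let $g$ be a weak metric on a four-manifold $M$. Assume one of the following:*

* *(a) $g\in W^{2,2}_{loc}$, and (1) holds for all smooth compactly supported $\kappa$;*
* *(b) $g$ is a finite-energy critical point;*
* *(c) $M$ is oriented and $W_g^+=0$ as a distribution.*

*Then:*

1. *$W_g\in L^p_{loc}$ for every $p<\infty$.*
2. *$M$ has a real-analytic atlas of charts of class $\mathcal G$, in each of which $g$ is conformal to a real-analytic Bach-flat metric.*
3. *If $M$ is closed, there are a homeomorphism $\Phi:M\to M$ of class $\mathcal G$ and a function $u$ with $\log u\in W^{1,4}$ such that $\Phi^*(u^2g)$ is a $C^\infty$ Bach-flat metric on $M$. The map $\Phi$ can be taken arbitrarily $C^0$-close to the identity. In case (a), $\log u\in W^{2,2}$ and $\Phi,\Phi^{-1}\in W^{3,s}$ for all $s<2$.*

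Case (a) is the endpoint of the theorem of [ACR]; for $q<2$ the energy is no longer finite on all uniformly elliptic $W^{2,q}$ metrics. Cases (b) and (c) do not assume that $\partial^2g$ is a function. The loss of regularity in $u$ and $\Phi$ is unavoidable.

**Proposition B.** *There is a continuous $W^{2,2}$ metric $g$ on $S^4$ with $W_g=0$ and the following property. Whenever $\Phi\in\mathcal G$ and $\Phi^*(u^2g)$ is a smooth metric, both $u$ and $1/u$ are unbounded, and neither $\Phi$ nor $\Phi^{-1}$ is Lipschitz, $W^{2,4}$ or $W^{3,2}$.*

The construction of coordinates works in all dimensions.

**Theorem C.** *Let $g$ be a weak metric with $W_g\in L^p_{loc}$, where $n/2<p<\infty$. Near each point there are $\phi\in W^{1,n}$ and a chart $y$ of class $\mathcal G$ such that $\hat g=y_*(e^{2\phi}g)$ is a continuous, scalar-flat metric in harmonic coordinates, and $\hat g\in W^{2,q}_{loc}$ for all $q<p$.*

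**Corollary D.** *If a weak metric satisfies $W_g=0$, then locally $e^{2\psi}g=f^*g_{\mathbb R^n}$ with $f\in\mathcal G$ and $\psi\in W^{1,n}$. On a closed manifold, $\Phi^*(u^2g)$ is smooth for some $\Phi\in\mathcal G$ and some $u$ with $\log u\in W^{1,n}$.*

This removes the Hölder hypothesis from [JLS].

### Method

The bootstrap of [ACR] gains nothing at $q=2$. Indeed, the model equation $\Delta v=Vv$ in $\mathbb R^4$, with $v,V\in L^2$, has the local solution $v=|x|^{-2}/\log(1/|x|)$, which lies in no $L^{2+\delta}$.

We use instead that the Bach equation is an overdetermined elliptic system for each of $W^\pm$, with divergence-free principal part. In §3 we prove an $L^1$ estimate for this system with $W^{1,4}$ coefficients. It is modelled on the constant-coefficient estimates of Bourgain–Brezis [BB] and Van Schaftingen [VS], and especially on Maz'ya's quadratic inequality [Ma].

Scalar curvature gauges and harmonic coordinates are standard in this subject [DK, TV, ACR]. Coulomb frames are used in related problems in [LM, MR].

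## 2. Linear tools

Write $I_m=(-\Delta)^{-m/2}$, $R_j=\partial_jI_1$ and $s^*=ns/(n-s)$. An exponent $s-$ means every exponent in $[1,s)$. Repeated indices are summed. We often omit the subscript $loc$.

Besides the Sobolev, Hardy–Littlewood–Sobolev and Trudinger inequalities and classical elliptic theory, we use the following results.

* **Commutators** [CRW]. If $Y$ is a smooth symbol, homogeneous of degree zero, and $1<s<\infty$, then $\|[Y(D),a]\|_{L^s\to L^s}\le C\|Y\|_{C^N(S^{n-1})}\|a\|_{BMO}$, with $N=N(n)$. Also $\|a\|_{BMO}\le C\|\nabla a\|_n$.
* **Coulomb gauge** ([U], in the form [GZ, Theorem 1.2]). If $\omega$ is an $\mathfrak{so}(n)$-valued one-form with small $L^n$ norm on a ball $B$, there is $O\in W^{1,n}(B,SO(n))$ such that $O^{-1}dO+O^{-1}\omega O$ is divergence-free. The cited statement covers smooth $\omega$ and gives $\|dO\|_n\le C\|\omega\|_n$. The general case follows by weak limits.
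* **Gehring's lemma** [Gi, Ch. V]. If $v\in L^2(B)$, $B\subset\mathbb R^4$, and $\|v\|_{L^2(B_r)}\le Cr^{-1}\|v\|_{L^{4/3}(B_{2r})}$ for all balls $B_{2r}\subset B$, then $v\in L^{2+\delta}_{loc}$ for some $\delta>0$.
* **Quasiregular maps** [Ri, IM]. A nonconstant continuous map $f\in W^{1,n}_{loc}$ with $|Df|^n\le C\det Df$ is open and discrete, with positive local indices. Quasiconformal homeomorphisms have quasiconformal inverses, satisfy the chain rule and the change of variables formula, and preserve $W^{1,n}_{loc}$ under composition.

Call a constant-coefficient operator $\sum_{|\alpha|=m}A_\alpha\partial^\alpha$ *elliptic* if its symbol $A(i\xi)$ is injective for all real $\xi\ne0$. The first lemma uses the commutator method of [CFL].

**Lemma 1.** *Let $\mathcal K$ be a compact set of elliptic operators of order $m$, and let $J\subset(1,\infty)$ be finite. There are $\varepsilon,C>0$ with the following property. If $A:\mathbb R^n\to\mathcal K$ and $\|\nabla A\|_n\le\varepsilon$, then $T=\sum A_\alpha(x)R^\alpha$ has a left inverse $S$, the same for all $s\in J$, with $\|S\|_{L^s\to L^s}\le C$. If the symbols are square matrices, $S$ is a two-sided inverse. The same holds if some Riesz transforms are placed to the left of the coefficients.*

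*Proof.* The function $\sigma(A,\xi)=(A(i\xi)^*A(i\xi))^{-1}A(i\xi)^*$ is smooth near $\mathcal K\times S^{n-1}$. Expand it in spherical harmonics as $\sum_j\sigma_j(A)Y_j(\xi)$. The supremum and Lipschitz norms of $\sigma_j$ on $\mathcal K$ decay faster than any power of $j$, while $\|Y_j\|_{C^N}$ grows polynomially. Hence $S_0=\sum_j\sigma_j(A(x))Y_j(D)$ is bounded on $L^s$, and
$$S_0T=I+\sum_{j,\alpha}\sigma_j(A)\,[Y_j(D),A_\alpha]R^\alpha .$$
The last sum has norm $O(\varepsilon)$. Define $S=(S_0T)^{-1}S_0$ by a Neumann series.

For square symbols, $TS_0=I+\sum A_\alpha[R^\alpha,\sigma_j(A)]Y_j(D)$ is also invertible. Moving Riesz transforms across the coefficients changes $T$ by $O(\varepsilon)$. ∎

Coefficients given on a ball are extended to $\mathbb R^n$ by inversion in its boundary. This preserves their range and doubles $\int|\nabla A|^n$. So Lemma 1 applies to coefficients in $\mathcal A$ on every sufficiently small ball.

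**Lemma 2.** *Let the leading coefficients below lie in $\mathcal A$ and take values in a compact set of elliptic operators. All spaces are local.*

*(i) Suppose $A^i\partial_iv=Vv+f$, with $v,V\in L^n$, $f\in L^p$ and $n/2\le p<n$. Then $v\in W^{1,p}$. If $V=0$, this holds for all $n/2\le p<\infty$.*

*(ii) Let $n=4$. Suppose $\partial_i\partial_j(A^{ij}v)=\partial_i(V_1^iv)+V_0v$, with $V_1\in L^4$, $V_0\in L^2$, and $v\in L^s$ for some $s>2$. Then $v\in L^t$ for all $t<\infty$.*

Here $A^i\partial_iv$ means $\partial_i(A^iv)-(\partial_iA^i)v$.

*Proof.* Let $\eta$ be a cutoff supported in a small ball, and let $z=\eta v$. Set the lower-order coefficients equal to zero outside the ball, so that their norms are small.

(i) Let $p<n$. We have $\partial_i(A^iz)=V'z+f'$, where $V'$ is small in $L^n$ and $f'\in L^p$ has compact support. By Lemma 1,
$$z=SI_1(V'z)+SI_1f' .$$
The operator $SI_1V'$ is a contraction on both $L^n$ and $L^{p^*}$, and $SI_1f'$ lies in both spaces. The Neumann series gives $z\in L^{p^*}$. Thus $f'':=\partial_i(A^iz)\in L^p$.

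For difference quotients $\delta_\tau$ we have
$$R_i(A^i\delta_\tau z)=\delta_\tau I_1f''-R_i\big((\delta_\tau A^i)\,z(\cdot+\tau)\big).$$
Hence $\|\delta_\tau z\|_p\le C(\|f''\|_p+\|\nabla A\|_n\|z\|_{p^*})$, and $z\in W^{1,p}$.

Next, let $z\in W^{1,s}$ be any compactly supported function, and let $s,p\in J$. Then $(-\Delta)^{1/2}z=S(A^i\partial_iz)$, where now $S$ is the left inverse of $A^iR_i$. Therefore
$$\|\nabla z\|_p\le C\|A^i\partial_iz\|_p\tag{2}$$
whenever the right side is finite. If $V=0$ and $p\ge n$, the first part gives $v\in W^{1,n-}\subset L^p$, and (2) applies to $\eta v$.

(ii) We have
$$\begin{gathered}\partial_i\partial_j(A^{ij}z)=\partial_i(V_1^iz+G^i)+V_0z+F,\\ |G|\le C|\nabla\eta||v|,\qquad |F|\le C(|\nabla^2\eta|+|\nabla\eta||V_1|)|v|.\end{gathered}\tag{3}$$
We may assume $2<s<4$. The map $z\mapsto S(R_iI_1(V_1^iz)+I_2(V_0z))$ is a contraction on $L^s$ and on $L^{s^*}$. The functions $I_1G$ and $I_2F$ lie in both spaces. So $v\in L^{s^*}$. Since $s^*>4$, we can repeat the argument with $s$ arbitrarily close to $4$. ∎

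Apply (i) to $\nabla v$, adding the equation $\operatorname{curl}\nabla v=0$. For a weak metric $g$ and $n/2\le p<\infty$, this gives
$$v\in W^{1,n},\quad g^{ij}\partial_i\partial_jv\in L^p\quad\Longrightarrow\quad v\in W^{2,p}.\tag{4}$$

## 3. The endpoint estimate

Let $n=4$. Let $\mathcal W^\pm\subset\Lambda^\pm\otimes\Lambda^\pm$ be the spaces of self-dual and anti-self-dual algebraic Weyl tensors on $\mathbb R^4$. For an invertible matrix function $E=(E_a^i)$ and a function $v$ with values in one of $\mathcal W^\pm$, put
$$(Lv)_{bd}=\partial_i\partial_j(E_a^iE_c^jv_{abcd}).$$
Contraction with a nonzero vector is injective on $\Lambda^\pm$, so $L$ has injective symbol.

**Proposition 3.** *Let $E:\mathbb R^4\to GL(4)$ take values in a fixed compact set. There are $\varepsilon,C>0$, depending only on that set, with the following property. Suppose $\|\nabla E\|_4\le\varepsilon$, $v\in L^2(\mathbb R^4,\mathcal W^\pm)$, and $Lv=F+\partial_iG^i$. Then*
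$$\|v\|_2\le C(\|F\|_1+\|G\|_{4/3}).$$

*Proof.* Assume the right side is finite, and write $\|T\|_{-2}=\||\xi|^{-2}\hat T\|_2$. Since $\|\partial_iG^i\|_{-2}\le C\|G\|_{4/3}$, the number $N=\|F\|_{-2}$ is finite. Lemma 1 gives
$$\|v\|_2\le C\|Lv\|_{-2}\le C(N+\|G\|_{4/3}).\tag{5}$$

For $\zeta\in C_c^\infty(B_1)$, set $T[\zeta](x,r)=\langle T,\zeta((\cdot-x)/r)\rangle$. Let $\|\cdot\|_*$ be the norm of $L^2(\mathbb R^4\times(0,\infty),r^{-5}dx\,dr)$. By Plancherel's theorem,
$$\|T[\zeta]\|_*\le C_\zeta\|T\|_{-2}.$$
For radial $\zeta\ne0$, the two sides are proportional with a positive constant.

Fix the index $d$. For each $x$, consider the vector field $f^l(z)=E_b^l(x)F_{bd}(z)$, and write
$$f^l[\zeta](x,r)=E_b^l(x)F_{bd}[\zeta](x,r),\qquad D[\zeta]=f^l[\partial_l\zeta].$$

*Step 1: the divergence term $D[\zeta]$ is small.* Write $F=Lv-\partial_iG^i$. The contribution of $Lv$ to $D[\zeta](x,r)$ is
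$$r^{-2}\int E_b^l(x)E_a^i(z)E_c^j(z)v_{abcd}(z)\,(\partial_i\partial_j\partial_l\zeta)\Big(\frac{z-x}r\Big)\,dz .$$
If $E_b^l(x)$ is replaced by $E_b^l(z)$, the integrand vanishes, because $v$ is antisymmetric in $a,b$. This contribution is therefore at most
$$Cr^{-2}\int_{B_r(x)}|E(z)-E(x)|\,|v(z)|\,dz$$
in absolute value.

Let $\gamma$ be the maximal function of $|\nabla E|$. Then $|E(z)-E(x)|\le C|z-x|(\gamma(x)+\gamma(z))$ almost everywhere [H]. By Minkowski's inequality, the $L^2(r^{-5}dr)$ norm of the contribution is at most
$$C\int\frac{|E(z)-E(x)|}{|z-x|^4}|v(z)|\,dz\le C\big(\gamma\,I_1|v|+I_1(\gamma|v|)\big)(x).$$
Now $I_1$ maps $L^2$ to $L^4$ and $L^{4/3}$ to $L^2$, and $\|\gamma\|_4\le C\varepsilon$. Hence
$$\|D[\zeta]\|_*\le C_\zeta(\varepsilon\|v\|_2+\|G\|_{4/3}).\tag{6}$$

*Step 2: a quadratic identity.* Fix a real radial function $0\ne\chi\in C_c^\infty(B_1)$, and put $\chi_j(Y)=Y_j\chi(Y)$. For all $Y,Z\in\mathbb R^4$,
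$$\delta_{jl}\chi(Y)=\partial_l\chi_j(Y)-Z_j\partial_l\chi(Y)-(Y_j-Z_j)\partial_l\chi(Y).$$
Take $Y=(y-x)/r$ and $Z=(z-x)/r$. Multiply by $f^l(y)f^j(z)\chi(Z)$ and integrate in $y$ and $z$. We obtain
$$|f[\chi]|^2\le D[\chi_j]f^j[\chi]-D[\chi]f^j[\chi_j]+C\iint_{B_r(x)^2}\frac{|y-z|}r|F(y)||F(z)|\,dy\,dz.$$

Integrate against $r^{-5}dx\,dr$. For fixed $y,z,r$, the set of $x$ with $y,z\in B_r(x)$ has measure at most $Cr^4$, and it is empty unless $r>|y-z|/2$. Since
$$\int_{|y-z|/2}^\infty|y-z|\,r^{-2}dr=2,$$
the last term contributes at most $C\|F\|_1^2$.

Sum over $d$, and use (6) and the uniform invertibility of $E$:
$$N^2\le C(\varepsilon\|v\|_2+\|G\|_{4/3})N+C\|F\|_1^2 .$$
Thus $N\le C(\varepsilon\|v\|_2+\|G\|_{4/3}+\|F\|_1)$. Insert this in (5) and absorb the term $C\varepsilon\|v\|_2$. ∎

## 4. Frames for weak metrics

### Curvature

The algebra $\mathcal A$ is stable under smooth functions. It acts by multiplication on $W^{1,s}$ for $s<n$, and hence by duality on $W^{-1,n}$. For distributions that are also locally integrable, this is the pointwise product. Moreover, $L^{n/2}\subset W^{-1,n}$. So every curvature expression $a(g)\partial^2g+b(g)(\partial g,\partial g)$ is defined in $W^{-1,n}$.

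These operations are continuous under uniformly bounded convergence in $W^{1,n}$, by dominated convergence. Mollification provides such approximations. It preserves uniform invertibility of matrices, because Poincaré's inequality keeps the mollified function close to the essential range. Consequently the classical identities for connection and curvature used below remain valid for weak metrics.

A **gauge** for $g$ is a pair $(\vartheta,\phi)$, where $\vartheta=(\vartheta^a)\in\mathcal A$ is a $g$-orthonormal coframe and $\phi\in W^{1,n}$. Let $E_a=E_a^i\partial_i$ be the dual frame, and put $\theta=e^\phi\vartheta$ and $\mu=\sqrt{\det g}$. Define the $\mathfrak{so}(n)$-valued one-form $\omega$, and then $\Omega$ and $K$, by
$$d\theta^a=-\omega_{ab}\wedge\theta^b,\qquad \Omega=d\omega+\omega\wedge\omega,\qquad K_{abcd}=\Omega_{ab}(E_c,E_d).$$

The form $\omega$ is linear in $(\partial\vartheta,\partial\phi)$, with coefficients smooth in $\vartheta$. So $\omega\in L^n$ and $K\in W^{-1,n}$, even when $\phi$ is unbounded.

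For smooth data, $e^{-2\phi}K$ is the curvature of $e^{2\phi}g$ in the coframe $\theta$. By approximation, $K$ is always an algebraic curvature tensor. Its Weyl part is $w_{abcd}=W_g(E_a,E_b,E_c,E_d)$, and
$$K_{abab}=\operatorname{Scal}_g-2(n-1)\Delta_g\phi-(n-1)(n-2)|d\phi|_g^2.\tag{7}$$

### Changes of coordinates

The facts on quasiconformal maps in §2 show that $\mathcal G$ is closed under composition and inversion. For example, $D(f^{-1})=(e^{-\psi}H^{-1})\circ f^{-1}$.

By Trudinger's inequality, $e^{\pm\psi}$ lies in every $L^s$, $s<\infty$. Hölder's inequality and mollification then give the following rules for $f\in\mathcal G$ and $1<s<\infty$.

* Composition with $f$ maps $L^s$ to $L^{s-}$ and $W^{1,s}$ to $W^{1,s-}$.
* If $s\le n$, multiplication by $e^{\pm\psi}$ or $Df$ maps $W^{1,s}$ to $W^{1,s-}$. Hence composition maps $W^{2,s}$ to $W^{2,s-}$.
* If $\alpha$ is a form with $\alpha,d\alpha\in L^s$, then $df^*\alpha=f^*d\alpha$.

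Suppose gauges on the source and target satisfy $\theta=f^*\theta'$. Pulling back the first structure equation gives $\omega=f^*\omega'$. If $\Omega'\in L^s$ for some $s>1$, we can also pull back the second, obtaining
$$\Omega=f^*\Omega',\qquad e^{-2\phi}K=(e^{-2\phi'}K')\circ f.\tag{8}$$
In dimension four, the two Weyl energies are then equal.

We will twice use the following **blow-up property**. Let $\psi\in W^{1,n}$, $H\in\mathcal A$, $x_j\to x_0$ and $r_j\to0$. On $B_2$, put
$$H_j(z)=H(x_j+r_jz),\qquad\psi_j(z)=\psi(x_j+r_jz)-c_j,$$
where $c_j$ makes $\psi_j$ have mean zero. Their gradients tend to zero in $L^n(B_2)$. By the Poincaré and Trudinger inequalities, along a subsequence,
$$e^{\pm\psi_j}\to1,\qquad H_j\to H_0\qquad\text{in }L^s(B_2)\text{ for all }s<\infty,\tag{9}$$
where $H_0$ is constant.

### A good gauge

**Proposition 4.** *Near each point, a weak metric has a gauge with $\det\vartheta>0$, $K_{abab}=0$ and $\partial_i\omega_{ab,i}=0$. It has the following properties.*

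*(i) Let $n/2\le p<\infty$. If $W_g\in L^p$, or if $n=4$ and $W_g^+\in L^p$, then $\omega\in W^{1,p}$.*

*(ii) If $n=4$ and $g\in W^{2,2}$, then $\vartheta,\phi\in W^{2,2}$.*

*Proof.* Restrict $g$ to a small ball and extend its coefficients by inversion, so that $\|\nabla g\|_n\le\varepsilon$. With $a^{ij}=\mu g^{ij}$, the vanishing of (7) is an equation
$$\partial_i(a^{ij}\partial_j\phi)=\partial_iX^i+X^0-\tfrac{n-2}2a^{ij}\partial_i\phi\,\partial_j\phi,$$
where $|X^i|\le C|\nabla g|$ and $|X^0|\le C|\nabla g|^2$. We seek $\partial_j\phi=R_jf$ with $f\in L^n(\mathbb R^n)$. It suffices to solve
$$R_i(a^{ij}R_jf)=R_iX^i+I_1\big(X^0-\tfrac{n-2}2a^{ij}R_if\,R_jf\big).$$
The operator on the left is invertible by Lemma 1, and $I_1$ maps $L^{n/2}$ to $L^n$. The contraction principle gives a solution with $\|\nabla\phi\|_n\le C\varepsilon$.

The connection form $\omega^0$ of the gauge $(g^{1/2}dx,\phi)$ is now small in $L^n$. Let $O$ be a Coulomb gauge for it, and set $\vartheta=O^{-1}g^{1/2}dx$. Then $\omega=O^{-1}dO+O^{-1}\omega^0O$ is divergence-free.

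(i) Let $\mathcal Z\subset\Lambda^2\otimes\Lambda^2$ consist of the tensors
$$P_{ac}\delta_{bd}+P_{bd}\delta_{ac}-P_{ad}\delta_{bc}-P_{bc}\delta_{ad},$$
with $P$ symmetric and trace-free. Let $\Pi$ be the orthogonal projection onto $\mathcal Z^\perp$. Since $K$ has zero scalar part, $\Pi K=w$. Thus
$$\Pi\big(E_c^iE_d^j(\partial_i\omega_{ab,j}-\partial_j\omega_{ab,i})\big)=w+V\omega,\qquad\partial_i\omega_{ab,i}=0,\tag{10}$$
with $|V|\le C|\omega|$.

We check that (10) is elliptic. Suppose $\beta$ lies in the kernel of its symbol at $\xi\neq0$. Then $T_{abcd}=(\xi\wedge\beta_{ab})(E_c,E_d)$ belongs to $\mathcal Z$; let $P$ be the associated matrix. Rotate the frame so that $\xi$ is a multiple of $\vartheta^1$. Then $T_{abcd}=0$ whenever $c,d\ge2$.

Given $c\ge2$ and $a\ne c$, choose $b=d\ge2$ different from $a$ and $c$. This is possible because $n\ge4$, and it gives $P_{ac}=0$. Taking $a=c$ and $b=d$ gives $P_{cc}+P_{dd}=0$ for distinct $c,d\ge2$, with no summation. There are at least three such indices, so these diagonal entries vanish. As $P$ is trace-free, $P=0$. Hence $\xi\wedge\beta=0$. Together with $\xi\cdot\beta=0$, this gives $\beta=0$.

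For the statement about $W^+$, let $\Pi$ project onto $(\mathcal Z\oplus\mathcal W^-)^\perp$, so that $\Pi K=w^+$. Recall that in dimension four, $\mathcal Z$ is the symmetric part of $(\Lambda^+\otimes\Lambda^-)\oplus(\Lambda^-\otimes\Lambda^+)$. Contracting the first factor of $T$ with any two-form gives a decomposable form, and a decomposable anti-self-dual form is zero. Contracting with $\Lambda^+$ shows that the $\mathcal Z$ component of $T$ vanishes. Contracting with $\Lambda^-$ then gives $T=0$. So this system is elliptic too.

Lemma 2(i) now proves (i) for $p<n$. For $p\ge n$, it first gives $\omega\in W^{1,n-}$. Then $V\omega\in L^p$, and we apply the lemma again, treating $V\omega$ as part of $f$.

(ii) Equation (7) gives $g^{ij}\partial_i\partial_j\phi\in L^2$, so $\phi\in W^{2,2}$ by (4). Hence $\omega^0\in W^{1,2}$. By (i), $\omega\in W^{1,2}$. Therefore $dO=O\omega-\omega^0O\in W^{1,2}$, and $\vartheta\in W^{2,2}$. ∎

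## 5. Higher integrability of the Weyl tensor

We prove Theorem A(1). Work in the gauge of Proposition 4. Under any of (a), (b), (c), we have $\omega\in W^{1,2}$.

**Step 1: variations.** Let $k\in L^\infty\cap W^{2,2}$ be a symmetric matrix function with compact support. Put
$$\kappa=2k_{ab}\vartheta^a\otimes\vartheta^b,\qquad g_t=g+t\kappa,\qquad\Sigma_t=(I+2tk)^{1/2}.$$
Then $(\Sigma_t\vartheta,\phi)$ is a gauge for $g_t$. Its connection form is determined by
$$\omega_t\wedge\Sigma_t\vartheta=(\Sigma_t\omega-d\Sigma_t)\wedge\vartheta.\tag{11}$$
So $\omega_t$ is linear in $(\omega,d\Sigma_t)$, with coefficients smooth in $(\Sigma_t,\vartheta)$. Since $\mathcal A$ multiplies $W^{1,2}$, the curve $\omega_t$ is smooth in $W^{1,2}$, and $K_t$ is smooth in $L^2$. In particular, $\kappa$ is admissible.

Write $\mathbf W=\mathbf W^++\mathbf W^-$, where $\mathbf W^\pm=\int|W^\pm|^2d\mu_g$. The form $\operatorname{tr}(\Omega_t\wedge\Omega_t)$ is a fixed nonzero multiple of $(|w_t^+|^2-|w_t^-|^2)\,d\mu_{g_t}$. Its integral is independent of $t$ by the Chern–Weil formula, since $\omega_t-\omega$ has compact support. That formula extends from smooth to $W^{1,2}$ connections by approximation. Thus $\mathbf W^+(g_t)-\mathbf W^-(g_t)$ is constant.

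We claim that
$$\frac d{dt}\Big|_{t=0}\mathbf W^+(g_t)=\frac d{dt}\Big|_{t=0}\mathbf W^-(g_t)=0.\tag{12}$$
In case (b), this follows from admissibility. In case (c), $\mathbf W^+(g_t)$ has a minimum at $t=0$.

In case (a), Proposition 4(ii) gives $\kappa\in L^\infty\cap W^{2,2}$. On this space the first variation has the form
$$\int X_2\cdot\partial^2\kappa+X_1\cdot\partial\kappa+X_0\cdot\kappa,\qquad X_2\in L^2,\ X_1\in L^{4/3},\ X_0\in L^1.$$
The mollifications of $\kappa$ converge in $W^{2,2}$, and boundedly almost everywhere. So (1) extends to $\kappa$, and (12) follows.

**Step 2: the equation.** Differentiating (11) at $t=0$ gives
$$\dot\omega_{ab}=(E_bk_{ac}-E_ak_{bc})\vartheta^c+\omega*k,$$
where $*$ denotes a bilinear expression with coefficients smooth in $\vartheta$. Also $\dot K_{abcd}=(d\dot\omega+\omega*\dot\omega)_{ab}(E_c,E_d)+K*k$. For any algebraic curvature tensor $v$, it follows that
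$$v_{abcd}\dot K_{abcd}=-4v_{abcd}E_a^iE_c^j\partial_i\partial_jk_{bd}+U_1(v,\partial k)+U_0(v,k).$$
Here $U_1$ and $U_0$ are bilinear, with
$$|U_1|\le C(|\partial\vartheta|+|\omega|)\in L^4,\qquad|U_0|\le C(|\partial\omega|+|\omega|^2+|\omega||\partial\vartheta|)\in L^2.$$

Equation (12) reads $\int(2w^\pm_{abcd}\dot K_{abcd}+|w^\pm|^2\operatorname{tr}k)\mu\,dx=0$. Let $k$ range over smooth test functions. Then $v=\mu w^\pm\in L^2$ satisfies
$$Lv=\partial_i(V_1^iv)+V_0v,\qquad V_1\in L^4,\quad V_0\in L^2.\tag{13}$$

**Step 3: a reverse Hölder inequality.** Choose a ball $B$ on which $\|\nabla E\|_4+\|V_1\|_4+\|V_0\|_2\le\varepsilon$, and extend $E$ by inversion. For $B_{2r}\subset B$, take a standard cutoff $\eta\in C_c^\infty(B_{2r})$ equal to one on $B_r$. Apply Proposition 3 to the localized equation (3). Hölder's inequality gives
$$\|\eta v\|_2\le C\varepsilon\|\eta v\|_2+Cr^{-1}\|v\|_{L^{4/3}(B_{2r})}.$$
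For small $\varepsilon$, the first term on the right is absorbed. Gehring's lemma gives $v\in L^{2+\delta}$. Lemma 2(ii), applied to (13), then gives $v\in L^p$ for all $p<\infty$. This holds for both signs and proves Theorem A(1). ∎

## 6. Proof of Theorem C

Use the gauge of Proposition 4, centred at the origin. Since $\omega\in W^{1,p}$ and $p>n/2$, we have $\omega\in L^{t_0}$ for some finite $t_0>2p$. Choose exponents
$$2p<t<t_0,\qquad\frac1{t_1}=\frac1t-\frac1{t_0},\qquad s<n\ \text{ with }\ s^*>t_1.$$

Rescale by a factor $r\to0$. That is, replace the coefficients $\vartheta,\phi,\omega$ by $\vartheta(rx)$, $\phi(rx)-c_r$ and $r\omega(rx)$. Up to a dilation, this changes $e^{2\phi}g$ only by a constant factor. By (9), along a sequence, $\vartheta\to\vartheta_0$ and $e^{\pm\phi}\to1$ in every $L^\sigma(B_1)$, $\sigma<\infty$. Here $\vartheta_0$ is constant and $\det\vartheta_0>0$. Since $t_0>n$, we also have
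$$\|\nabla\vartheta\|_{L^n(B_1)}+\|\nabla\phi\|_{L^n(B_1)}+\|\omega\|_{L^{t_0}(B_1)}\to0.$$

**Step 1: harmonic functions.** The harmonic equation for $e^{2\phi}g$ is $g^{ij}\partial_i\partial_jy+b^j\partial_jy=0$, where $b\to0$ in $L^n(B_1)$. Extend $g$ by inversion and $b$ by zero. Seek $y^\alpha=x^\alpha+v^\alpha$ with $\partial_jv^\alpha=R_jI_1f^\alpha$. The equation becomes
$$g^{ij}R_iR_jf^\alpha+b^jR_jI_1f^\alpha=-b^\alpha.$$
By Lemma 1 and a Neumann series, it has a solution with $\|f\|_s\to0$. So $y\in W^{2,s}(B_1)$ and $Dy\to I$ in $L^{s^*}(B_1)$. Normalizing $y(0)=0$, we get $y\to\mathrm{id}$ uniformly.

**Step 2: the differential in the frame.** Write $dy^\alpha=h_a^\alpha\theta^a$, so that
$$Dy=e^\phi h\vartheta.\tag{14}$$
Then $h\in W^{1,s-}$, and $h\to h_0:=\vartheta_0^{-1}$ in $L^{t_1}(B_1)$.

The Hessian of $y^\alpha$ for $e^{2\phi}g$ has frame components $e^{-\phi}(E_bh_a^\alpha+\omega_{ac}(E_b)h_c^\alpha)$. It is symmetric and trace-free almost everywhere. Hence
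$$|E_ah_b-E_bh_a|+\Big|\sum_aE_ah_a\Big|\le C|\omega||h|.$$
The expressions on the left form an elliptic div–curl system. Take $\eta\in C_c^\infty(B_1)$ equal to one on $B_{1/2}$. Estimate (2) gives
$$\|\nabla(\eta(h-h_0))\|_t\le C\big(\|\omega\|_{t_0}\|h\|_{t_1}+\|h-h_0\|_t\big)\to0.$$
Since $t>n$, $h\to h_0$ uniformly on $B_{1/2}$.

**Step 3: injectivity.** Fix $r$ so small that $h$ is uniformly invertible with positive determinant on $B_{1/2}$, and $|y(x)-x|<1/16$ there. By (14), $y$ is quasiregular on $B_{1/2}$.

The straight-line homotopy shows that $y|_{B_{1/3}}$ has degree one over $B_{3/16}$, and this ball contains $y(B_{1/8})$. The degree is a sum of positive local indices, so $y$ is injective on $B_{1/8}$. By (14), it is a chart of class $\mathcal G$ there.

**Step 4: the new metric.** The coframe $\hat\theta=y_*\theta$ has coefficient matrix $h^{-1}\circ y^{-1}\in W^{1,2p}$. Therefore $\hat g=\sum_a\hat\theta^a\otimes\hat\theta^a$ is a continuous $W^{1,2p}$ metric, with gauge $(\hat\theta,0)$.

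By (8), its curvature lies in $L^{p-}$ and its scalar curvature is zero. The equation $d(e^{(n-2)\phi}*_gdy^\alpha)=0$ transforms into $d*_{\hat g}dy^\alpha=0$, so the coordinates are harmonic. Thus [DK]
$$\hat g^{kl}\partial_k\partial_l\hat g_{ij}=-2\operatorname{Ric}_{ij}+Q_{ij}(\hat g,\partial\hat g),\tag{15}$$
where $Q$ is quadratic in $\partial\hat g$. The right side lies in $L^{p-}$, and (4) gives $\hat g\in W^{2,p-}$. ∎

## 7. Proofs of Theorem A and Corollary D

### Local analyticity

Let $g$ be as in Theorem A. Apply the construction of §6 with $p=5$, so that $\hat g\in W^{2,s}$ for some $s>4$.

We first show that $\hat g$ is critical. By §4, $\hat\omega=y_*\omega\in W^{1,4-}$. The identity $\nabla^{\hat g}\hat\theta^a=-\hat\omega_{ab}\otimes\hat\theta^b$ then gives
$$\hat\theta\in W^{2,4-}.\tag{16}$$
Let $\hat\kappa$ be a smooth compactly supported symmetric tensor in the $y$-coordinates. Set $k_{ab}=\hat\kappa(\hat E_a,\hat E_b)\circ y$. Then $k\in W^{2,4-}\subset L^\infty\cap W^{2,2}$, so $k$ is one of the variations in §5. By (8),
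$$\mathbf W(\hat g+2t\hat\kappa)=\mathbf W(g_t).$$
By (12), $\hat g$ is stationary.

The first variation formula [Bes, 4.76] and the Bianchi identities extend to $W^{2,s}$ metrics, $s>n$, as distributions, by smooth approximation. So $\hat g$ is Bach-flat. As it is also scalar-flat, its Ricci tensor $\rho$ satisfies the standard equation [TV, ACR]
$$\Delta_{\hat g}\rho=\operatorname{Rm}*\rho.\tag{17}$$

In coordinates, (17) says that $\partial_k\partial_l(\hat g^{kl}\rho)\in\partial L^s+L^{s/2}\subset W^{-1,s}$. Since $\hat g$ is Lipschitz, Lemma 1 and difference quotients, as in Lemma 2, give $\rho\in W^{1,s}$. Then (15) gives $\hat g\in W^{3,s}\subset C^{2,\alpha}$. Schauder theory, applied alternately to (17) and (15), gives $\hat g\in C^\infty$.

Substituting (15) in (17) yields an analytic elliptic system with principal part $\hat g^{kl}\hat g^{pq}\partial_k\partial_l\partial_p\partial_q\hat g_{ij}$. Smooth solutions of such systems are analytic [Mo]. So $\hat g$ is analytic.

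### Transition maps

Regularity of conformal maps between smooth metrics is classical; see the references in [JLS]. We include a proof for our class.

**Lemma 5.** *A map $f\in\mathcal G$ that is conformal between smooth metrics $g_1,g_2$ is a smooth diffeomorphism. If the metrics are analytic, so is $f$.*

*Proof.* Working locally, make both metrics scalar-flat by smooth conformal factors, and use harmonic coordinates on the target. These changes are analytic when the metrics are.

Write $f^*g_2=e^{2\phi}g_1$ and $Df=e^\psi H$. Then $\phi-\psi\in\mathcal A$. If $\theta_2$ is a smooth orthonormal coframe for $g_2$, the pair $(e^{-\phi}f^*\theta_2,\phi)$ is therefore a gauge for $g_1$. By (7) and (8),
$$2\Delta_{g_1}\phi+(n-2)|d\phi|_{g_1}^2=0.$$
So $e^{(n-2)\phi/2}\in W^{1,n-}$ is weakly harmonic. It is smooth, and it is positive by the strong maximum principle.

The components of $f$ are weakly harmonic for $e^{2\phi}g_1$, so they are smooth. In the analytic case, all these functions are analytic. The same argument applies to $f^{-1}$. ∎

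The charts $y$ thus form an analytic atlas, which proves Theorem A(2).

### The smooth structure

Homeomorphic four-manifolds need not be diffeomorphic, so the global statement requires another argument. We adapt the mollification and projection argument of Schoen–Uhlenbeck [SU].

**Lemma 6.** *A homeomorphism $f:M\to M'$ of class $\mathcal G$ between closed smooth manifolds is a uniform limit of smooth diffeomorphisms.*

*Proof.* Embed $M'$ in $\mathbb R^N$, and let $\pi$ be the nearest-point projection from a tubular neighbourhood. Fix a smooth metric on $M$, with distance $d$ and volume element $dz$. Fix a smooth $\chi\ge0$ on $[0,\infty)$, supported in $[0,1)$, with $\chi(0)>0$. Put
$$f_r(x)=\frac{\int\chi(d(x,z)^2/r^2)f(z)\,dz}{\int\chi(d(x,z)^2/r^2)\,dz}.$$
For small $r$, the maps $\pi\circ f_r$ are smooth, and they converge uniformly to $f$.

We claim that they are local diffeomorphisms for small $r$. Otherwise there are $r_j\to0$ and $x_j\to x_0$ such that $D(\pi\circ f_{r_j})(x_j)$ is singular. Take a chart in which the fixed metric is Euclidean at $x_0$. There $Df=e^\psi H$, where $H\in\mathcal A$ is a uniformly injective $N\times n$ matrix with image $T_fM'$.

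By (9) and Sobolev embedding, a subsequence of the maps
$$z\mapsto\frac{f(x_j+r_jz)-f(x_j)}{r_je^{c_j}}$$
converges uniformly on $B_2$ to an injective linear map $H_0$ with image $T_{f(x_0)}M'$. The rescaled averaging kernels converge smoothly to a Euclidean mollifier. Hence $e^{-c_j}Df_{r_j}(x_j)\to H_0$.

Also, $D\pi(f_{r_j}(x_j))$ tends to the orthogonal projection onto $T_{f(x_0)}M'$. So $e^{-c_j}D(\pi\circ f_{r_j})(x_j)\to H_0$, a contradiction.

Thus $\pi\circ f_r$ is a covering map homotopic to the homeomorphism $f$. On each component it is surjective on $\pi_1$, so it is a diffeomorphism. ∎

*Proof of Theorem A(3).* Let $M'$ be $M$ with the analytic atlas just constructed. The identity $\iota:M\to M'$ is of class $\mathcal G$.

Gluing the metrics $\hat g$ by a partition of unity gives a smooth metric $g'$ on $M'$. It is locally conformal to them, and so it is Bach-flat. We have $\iota^*g'=u^2g$, where locally $\log u$ is $\phi$ plus a smooth function of $y$. In particular, $\log u\in W^{1,4}$.

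By Lemma 6, choose a diffeomorphism $F:M\to M'$ close to $\iota$, and set $\Phi=\iota^{-1}\circ F$. Then $\Phi^*(u^2g)=F^*g'$ is smooth and Bach-flat.

In case (a), Proposition 4 gives $\phi,\vartheta\in W^{2,2}$, so $\log u\in W^{2,2}$. By (16), $h^{\pm1}\in W^{2,4-}$. By (14), $Dy$ and $(Dy)^{-1}$ lie in $W^{2,2-}$. So does $D(y^{-1})=(Dy)^{-1}\circ y^{-1}$. Hence $\Phi,\Phi^{-1}\in W^{3,2-}$. ∎

*Proof of Corollary D.* Apply Theorem C with $p>n$. The metric $\hat g$ is scalar-flat, and it is Weyl-flat by (8). For $n\ge4$, the Bianchi identity then gives (17). The bootstrap above shows that $\hat g$ is smooth, and the classical Weyl–Schouten theorem shows that it is locally conformally flat. The global statement follows from Lemmas 5 and 6 exactly as above. ∎

## 8. Proof of Proposition B

Write $r=|x|$ and $\ell=\log(1/r)$. Choose a rotationally symmetric homeomorphism $f$ of $S^4$ that is a smooth diffeomorphism away from the poles. In stereographic coordinates centred at the poles, require $f(x)=\ell x$ near one pole and $f(x)=\ell^{-1}x$ near the other.

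Let $\lambda>0$ be smooth away from the poles and equal to $\ell^{\pm1}$ near them. Set $g=\lambda^{-2}f^*g_{S^4}$. Near the poles,
$$g=\frac4{(1+r^2\ell^{\pm2})^2}\Big((1\mp\ell^{-1})^2dr^2+r^2g_{S^3}\Big).$$
This metric is continuous, and $|\partial^2g|\le Cr^{-2}\ell^{-1}\in L^2$. So $g\in W^{2,2}$ and $W_g=0$.

Near the poles, $Df=\ell^{\pm1}(I\mp\ell^{-1}r^{-2}x\otimes x)$ and $\log\ell\in W^{1,4}$. Hence $f\in\mathcal G$.

Suppose $\Phi\in\mathcal G$ and $\Phi^*(u^2g)$ is a smooth metric. By Lemma 5, $f\circ\Phi$ is a smooth diffeomorphism. It follows that $u$ is comparable to $\lambda$, so $u$ and $1/u$ are unbounded.

It also follows that each of $\Phi$ and $\Phi^{-1}$ stretches the distance $r$ from some point to at least $cr\log(1/r)$. Neither map is therefore Lipschitz. In dimension four, $W^{2,4}$ functions have modulus of continuity $Cr(\log(1/r))^{3/4}$ [BW]. So neither map lies in $W^{2,4}$, which contains $W^{3,2}$. ∎
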